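# Plurigenera of varieties with large local systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a smooth complex projective variety $X$ carries a generically large semisimple local system of rank $N$, then $|mK_X|$ defines the Iitaka fibration for an integer $m$ which depends only on $N$, and not on $\dim X$. In particular, such a variety is birational to an étale quotient of an abelian variety if and only if $P_m(X)=1$.

## Introduction

A basic problem of birational geometry is to decide which pluricanonical system defines the Iitaka fibration. In general the answer depends on the dimension. For bounds in each fixed dimension, see [HM] in the case of general type and the recent preprint [OA] in general. For varieties of maximal Albanese dimension, the dimension plays no role. Kawamata [Ka] showed that such a variety is birational to an abelian variety when $\kappa=0$. Chen and Hacon [CH1] proved Kollár's conjecture that $P_2=1$ is enough. Jiang, Lahoz and Tirabassi [JLT] later showed that $|4K|$ always defines the Iitaka fibration.

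A variety has maximal Albanese dimension exactly when it carries a generically large local system of rank one. Kollár [Ko] began the corresponding theory for non-abelian fundamental groups. For varieties of general type with generically large fundamental group, he obtained $P_2\ge1$ and $P_4\ge2$, together with a birationality bound that grows with the dimension. For local systems of higher rank, the qualitative theory is due to Zuo [Zu] and to Campana, Claudon and Eyssidieux [CCE]. It describes $X$ after an étale cover of uncontrolled degree, and so gives no bound on $X$ itself.

Here we obtain bounds independent of the dimension in every rank. We show that for each $N$ there is an integer $m_N$ with the following properties (Theorem 4.5 and Corollary 4.6).

- If $X$ carries a generically large semisimple local system of rank $N$, then $|m_NK_X|$ defines the Iitaka fibration. Among such varieties, $P_{m_N}(X)=1$ characterizes those birational to étale quotients of abelian varieties.
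- If $X$ is of general type and carries any generically large local system of rank $N$, then $|mK_X|$ is birational for all $m\ge m_N+2$.
- If $X$ is an arbitrary smooth projective variety with $P_1(X)=P_{m_N}(X)=1$, then every local system of rank $N$ on $X$ has virtually solvable monodromy.

When the algebraic monodromy group is connected and reductive, only the size of its simple factors matters, and one characterizes abelian varieties themselves (Theorem 4.4). In the first statement above, neither semisimplicity nor the dependence on $N$ can be removed. Our constants are not explicit, and we do not treat non-linear groups.

The main difficulty is that the base of the Shafarevich map is an orbifold of unbounded dimension with unbounded isotropy. When it comes from a variation of Hodge structure and has large dimension, we show that it contains a point where the injectivity radius, averaged over all Galois conjugates, is bounded below (Proposition 2.5). The proof combines the Ax–Schanuel theorem [BT] with a cup product argument and a version of the arithmetic Margulis lemma [Br], [FHR]. We prove the latter by the method of almost laws from [CHL]. The passage from injectivity radii to Seshadri constants follows an idea of Hwang and To [HT]. Non-integral local systems are treated by applying the methods of [CH2] and [PP] on a spectral cover.

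## Conventions and Notations

(0.1) The ground field is $\mathbb C$, and $X$ always denotes a smooth projective variety. A fiber space is a surjective morphism of normal projective varieties with connected fibers.

(0.2) For $\mathbb Q$-divisors, $D_1\le D_2$ means that $D_2-D_1$ is effective, and $D_1\preceq D_2$ means that it is pseudo-effective. The Seshadri constant of a nef $\mathbb Q$-divisor $A$ at a smooth point $x$ is $\epsilon(A,x)$.

(0.3) We write $P_m(X)=h^0(X,mK_X)$. We say that $|mK_X|$ *defines the Iitaka fibration* if $P_m(X)>0$ and every pluricanonical map of $X$ factors rationally through the $m$-th one. The same then holds for all multiples of $m$.

(0.4) A representation $\rho$ of $\pi_1(X)$ is *generically large* if, for each positive dimensional subvariety $Z$ through a very general point, the fundamental group of the normalization of $Z$ has infinite image under $\rho$.

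(0.5) $H$ denotes a simple algebraic group of adjoint type, $\mathfrak h$ its Lie algebra, and $h=\dim H$. We regard $H$ as a subgroup of $GL(\mathfrak h)$ defined over $\mathbb Q$, and traces are taken on $\mathfrak h$. In Sections 2 and 3 all constants depend only on $H$.

## 1. Shafarevich Maps

In this section we fix the geometric setting and collect the known results that we use.

Let $\rho:\pi_1(X)\to H$ have Zariski dense image $\Gamma$. By Selberg's lemma there is an étale Galois cover $X'\to X$, with finite group $G$, such that $\rho(\pi_1(X'))$ is torsion free. Let $f':X'\dashrightarrow Y$ be the Shafarevich map of $\rho$ on $X'$ [Ko, Chapter 3]. It contracts a subvariety through a very general point if and only if that subvariety has finite monodromy.

After equivariant birational modifications, $Y$ is smooth and projective and $f'$ is a $G$-equivariant morphism. The action of $G$ on $X'$ is still free, and we replace $X$ by $X'/G$. We obtain a fiber space
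$$f:X\longrightarrow S=Y/G,\qquad n:=\dim S>0.$$
There is a $\mathbb Q$-divisor $\Delta$ on $S$, with coefficients of the form $1-1/e$, such that $K_Y$ is the pull-back of
$$\Lambda:=K_S+\Delta.$$
The monodromy of a general fiber $F$ of $f$ is a finite normal subgroup of $\Gamma$, and hence is trivial.

**Theorem 1.1** ([Zu], [CCE, Théorème 1]). *The restriction of $\rho$ to $\pi_1(X')$ descends to a generically large representation of $\pi_1(Y)$, and $Y$ is of general type. In particular $\Lambda$ is big.*

**Theorem 1.2** ([GS], [Kat], [Ey]; see also [CDY]). *Let $\mathbb K$ be a finite extension of $\mathbb Q_p$. To a Zariski dense representation $\rho:\pi_1(X)\to H(\mathbb K)$ one can attach a polynomial*
$$\chi_\rho(t)=t^e+s_1t^{e-1}+\dots+s_e,\qquad s_i\in H^0(X,S^i\Omega^1_X),\quad e\le h,$$
*compatibly with pull-back by surjective morphisms. Its roots are holomorphic $1$-forms on a generically finite cover of $X$. If all the $s_i$ restrict to zero on a smooth subvariety $Z$, then $\rho(\pi_1(Z))$ is bounded.*

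**Theorem 1.3** ([CP]). *Let $Y$ be smooth and projective with $K_Y$ pseudo-effective.*

*a. If $\mathcal G\subset\Omega^1_Y$ is a subsheaf, then $\det\mathcal G\preceq K_Y$.*

*b. If $\mathcal O_Y(B)\subset(\Omega^1_Y)^{\otimes e}$, then $B\preceq eK_Y$.*

Part b follows from part a. Indeed, for each movable curve class $\alpha$, the maximal slope of $\Omega^1_Y$ is at most $K_Y\cdot\alpha$. Maximal slopes are additive under tensor product [GKP], and one concludes by the duality of [BDPP].

**Theorem 1.4** ([HMX, Theorem 1.4]). *Let $(S,\Delta)$ be the quotient of a smooth projective variety of general type by a finite group. Then $|\lfloor M(K_S+\Delta)\rfloor|$ is birational for an integer $M$ depending only on $\dim S$.*

**Theorem 1.5.**

*a.* ([BP], [PT]) *Let $X'\to Y$ be a fiber space of smooth varieties whose general fiber $F'$ has $P_m(F')>0$. Then $K_{X'/Y}$ has a canonical semipositive singular metric $e^{-\theta}$. Over a dense open subset of $Y$ it is given by*
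$$e^{m\theta(x)}=\sup\Big\{|s(x)|^2:\ s\in H^0(F',mK_{F'}),\ \int_{F'}|s|^{2/m}\le1\Big\}.$$

*b.* ([FM, Theorem D]) *Let $g:Z\to V$ be a morphism of projective varieties with $Z$ smooth. Let $L$ be a line bundle on $Z$ with a singular metric whose curvature dominates the pull-back of a Kähler form on $V$, and let $\mathcal J$ be its multiplier ideal. Then $H^i(V,g_*(\omega_Z\otimes L\otimes\mathcal J))=0$ for $i>0$.*

A coherent sheaf $\mathcal F$ on an abelian variety $A$ satisfies $IT_0$ if $H^i(\mathcal F\otimes P)=0$ for all $i>0$ and all $P\in\operatorname{Pic}^0(A)$.

**Theorem 1.6** ([PP, Proposition 2.13]). *If $\mathcal F$ satisfies $IT_0$ and $U\subset\operatorname{Pic}^0(A)$ is a dense open set, then the map $\bigoplus_{P\in U}H^0(\mathcal F\otimes P)\otimes P^{-1}\to\mathcal F$ is surjective.*

**Theorem 1.7.**

*a.* ([JLT], [Ka]) *If $X$ has maximal Albanese dimension, then $|mK_X|$ defines the Iitaka fibration for all $m\ge4$. If moreover $\kappa(X)=0$, the Albanese map is birational.*

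*b.* ([Ko, 16.3]) *If $X$ is of general type and has a generically large linear representation, then $P_m(X)\ge1$ for all $m\ge2$.*

**Theorem 1.8** (Jordan, Mal'cev, Platonov; see [We, Chapters 3 and 10]). *There is a function $J(N)$ such that each virtually solvable subgroup of $GL_N(\mathbb C)$ has a triangularizable normal subgroup of index at most $J(N)$.*

## 2. Variations of Hodge structure

We keep the notation of Section 1. Call $\rho$ *strongly integral* if every Zariski dense $\rho':\pi_1(X)\to H$ with $\ker\rho'\subset\ker\rho$ has only algebraic integers as traces. In this section we assume that $\rho$ is strongly integral, and we bound the local positivity of $\Lambda$ from below. The first two lemmas are consequences of known theorems.

**Lemma 2.1.** *The traces of $\Gamma$ generate a totally real number field $k$, and $\Gamma\subset\mathbf H(k)$ for a $k$-form $\mathbf H$ of $H$. The sum of the conjugates $\rho^\sigma$, for $\sigma:k\to\mathbb R$, underlies a polarized integral variation of Hodge structure. Its algebraic monodromy group is the $\mathbb Q$-simple group $\operatorname{Res}_{k/\mathbb Q}\mathbf H$.*

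*Proof.* Let $\tau\in\operatorname{Aut}(\mathbb C)$, and let $C$ be an irreducible component of $\operatorname{Hom}(\pi_1(X),H)$ through $\rho^\tau$. A very general $\rho'\in C$ has kernel contained in $\ker\rho$ and acts irreducibly on $\mathfrak h$. Its image is infinite, so it is Zariski dense. Its traces are therefore algebraic, and hence all traces are constant on $C$.

Thus representations near $\rho^\tau$ are conjugate to it in $GL(\mathfrak h)$, and so differ from it by automorphisms of $H$. They lie in finitely many closed $H$-orbits, so $\rho^\tau$ is rigid in $H$. By [Si, Lemmas 4.4 and 4.5], its real Zariski closure is a real form of $H$, and it underlies a real variation of Hodge structure of weight zero, polarized by the Killing form.

The traces are algebraic and lie in a finitely generated field. So they generate a number field $k$, which is totally real by the above. By Vinberg [Vi], the form $\mathbf H$ exists, and $\Gamma$ preserves a lattice in $\operatorname{Lie}\mathbf H$ since its traces are integers. Summing over $\sigma$ gives the integral variation.

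Distinct $\sigma$ give distinct trace functions. By Goursat's lemma, $\Gamma$ is therefore Zariski dense in $\prod_\sigma H$. ∎

The monodromy period domain is a product $D=\prod_{\sigma\in\Sigma}D_\sigma$, where $\Sigma$ is the set of $\sigma$ for which $\mathbf H_\sigma(\mathbb R)$ is not compact. We have $\dim D_\sigma<h$, and $\Gamma$ acts properly on $D$.

The variation is constant on the fibers of $f'$, so it descends to $Y$. Let $\varphi:\tilde Y\to D$ be the period map on the universal cover. The induced map $Y\to\Gamma\backslash D$ is $G$-invariant. It is generically finite onto its image, since its fibers have finite monodromy. For $I\subset\Sigma$, put $D_I=\prod_{\sigma\in I}D_\sigma$, and let $\varphi_I:\tilde Y\to D_I$ be the projection of $\varphi$.

**Lemma 2.2.** *The generic rank of $\varphi_I$ is $\min(n,\dim D_I)$. If $n\ge h$, each $D_\sigma$ is a bounded symmetric domain.*

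*Proof.* Let $\check D$ be the compact dual of $D$, and put $\mathcal W=Y\times_{\Gamma\backslash D}D\subset Y\times\check D$. The Ax–Schanuel theorem [BT, Theorem 1.1] states the following. If $V\subset Y\times\check D$ is algebraic and $U$ is an analytic component of $V\cap\mathcal W$ with
$$\operatorname{codim}U<\operatorname{codim}V+\operatorname{codim}\mathcal W,$$
then $U$ projects into a proper weak Mumford–Tate subvariety of $Y$. Our monodromy group is $\mathbb Q$-simple, so any such subvariety through a Hodge generic point is contracted by the period map.

Suppose that the rank $e$ of $\varphi_I$ is less than both $n$ and $\dim D_I$. Let $y\in\tilde Y$ be very general and take
$$V=Y\times\{\varphi_I(y)\}\times\check D_{\Sigma\setminus I}.$$
The component $U$ through $(y,\varphi(y))$ has dimension $n-e>0$, and its codimension is $\dim D+e<\dim D+\dim D_I$. So the period map contracts a positive dimensional subvariety through a very general point, which is impossible.

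If $n\ge h$, then $\varphi_\sigma$ is somewhere a submersion. By Griffiths transversality, the Hodge structure on $\mathfrak h$ then has only the types $(-1,1),(0,0),(1,-1)$. Hence $D_\sigma$ is Hermitian symmetric. ∎

Fix an irreducible representation $W$ of $H$ with $\dim W>J(h)$, and put $\nu=(\dim W)^2$. A triangularizable subgroup of $H$ has an eigenvector in $W$. So by Theorem 1.8, no virtually solvable subgroup acts irreducibly on $W$.

Until Proposition 2.6 we assume that $n\ge\nu h$. Let $d_\sigma$ be the Bergman distance on $D_\sigma$, and let $G_\sigma\subset\mathbf H_\sigma(\mathbb R)$ be the stabilizer of $D_\sigma$. For a given $H$ there are only finitely many possible pairs $(G_\sigma,D_\sigma)$. For $z,z'\in D$ and $\gamma\in\Gamma$ put
$$d(z,z')=\frac1{|\Sigma|}\sum_{\sigma\in\Sigma}d_\sigma(z_\sigma,z'_\sigma),\qquad \ell_z(\gamma)=d(z,\gamma z).$$

**Lemma 2.3.** *There is a constant $\delta>0$ such that, for every $z\in D$, the set $R=\{\gamma\in\Gamma:\ell_z(\gamma)\le\delta\}$ generates a proper subalgebra of $\operatorname{End}(W)$.*

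*Proof.* By [Th], there are nontrivial words in two letters whose values on $U(h)\times U(h)$ are uniformly as close to $1$ as we wish. Choose such a word $w$ so that
$$\Phi(a,b)=\operatorname{tr}w(a,b)-h$$
satisfies $\log|\Phi(a,b)|\le-2$ whenever $a$ and $b$ lie in a common compact subgroup of $H$.

There is a constant $C$ such that, for $a,b\in G_\sigma$ and $x\in D_\sigma$,
$$\log|\Phi(a,b)|\le-1+C\big(d_\sigma(x,ax)+d_\sigma(x,bx)\big).$$
To see this we may fix $x$, by homogeneity. Near the stabilizer of $x$ the inequality holds by continuity. Elsewhere it holds because $\log\|a^{\pm1}\|$ is bounded linearly in $d_\sigma(x,ax)$.

For $a,b\in\Gamma$, the number $\Phi(a,b)$ is an integer of $k$. Its conjugates at the compact places have absolute value less than $1$. Summing over all places gives
$$\log|N_{k/\mathbb Q}\Phi(a,b)|\le|\Sigma|\big(-1+C\ell_z(a)+C\ell_z(b)\big).$$
Hence $\Phi(a,b)=0$ as soon as $\ell_z(a)+\ell_z(b)<1/C$.

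Let $e$ be the dimension of the span of all right translates of $\Phi$ under $H\times H$, and put $\delta=1/(3eC)$. Since $\ell_z$ is subadditive, $\Phi$ vanishes on $(R\times R)^e$. The spans of the translates of $\Phi$ by $(R\times R)^j$ increase with $j$, so they are stationary from $j=e$ on. It follows that $\Phi$ vanishes on $\langle R\rangle\times\langle R\rangle$, and hence on its Zariski closure.

Suppose that $R$ generates $\operatorname{End}(W)$. Then $\langle R\rangle$ is not virtually solvable, so its Zariski closure contains $SU(2)$ or $SO(3)$. Choose $a,b$ in this compact group generating a free group of rank two. Then $w(a,b)$ is a nontrivial unitary element, so $\Phi(a,b)\ne0$. This is a contradiction. ∎

The volume form of $D_\sigma$ pulls back to a closed semipositive form $v_\sigma$ on $Y$.

**Lemma 2.4.** *Let $U\subset Y$ be a connected set, open in the Euclidean topology, whose monodromy is not Zariski dense in $H$. Then each $v_\sigma$ is exact on $U$.*

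*Proof.* Let $Q\subsetneq\mathbf H_\sigma$ be the Zariski closure of $\rho^\sigma(\pi_1(U))$.

Suppose that $Q$ is reductive. By Mostow's theorem it is stable under a Cartan involution, so it preserves a proper totally geodesic submanifold of $D_\sigma$. Moving along geodesics to the nearest point, we deform $\varphi_\sigma$ equivariantly over $U$ into this submanifold. The volume form vanishes there, so $v_\sigma$ is exact on $U$.

Otherwise $Q$ lies in a proper real parabolic subgroup, by the Borel–Tits theorem. This subgroup fixes a point at infinity and is transitive on $D_\sigma$. The gradient $\xi$ of the corresponding Busemann function is invariant under it, and has constant divergence $c>0$. So the volume form equals $d(c^{-1}\iota_\xi\mathrm{vol})$, and this primitive descends to $U$. ∎

**Proposition 2.5.** *There is a point $z\in\varphi(\tilde Y)$ such that $\ell_z(\gamma)\ge\delta/2$ for all $\gamma\in\Gamma\setminus\{1\}$.*

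*Proof.* Suppose not. Let $\mathcal A_z^-(t)\subset\mathcal A_z^+(t)$ be the subalgebras of $\operatorname{End}(W)$ generated by the $\gamma$ with $\ell_z(\gamma)<t$ and with $\ell_z(\gamma)\le t$, respectively. Choose distinct numbers $t_1,\dots,t_\nu\in[\delta/2,\delta]$, and put
$$\Omega_j=\{z\in D:\mathcal A_z^-(t_j)=\mathcal A_z^+(t_j)\}.$$
Since $\Gamma$ acts properly, for $z'$ near $z$ we have
$$\mathcal A_z^-(t)\subset\mathcal A_{z'}^-(t)\subset\mathcal A_{z'}^+(t)\subset\mathcal A_z^+(t).$$
Thus $\Omega_j$ is open and $\mathcal A_z^+(t_j)$ is locally constant on it. The $\Omega_j$ are $\Gamma$-invariant. They cover $D$, because a chain of unital subalgebras of $\operatorname{End}(W)$ has fewer than $\nu$ jumps. They therefore induce an open cover $U_1,\dots,U_\nu$ of $Y$.

The monodromy of a component of $U_j$ normalizes an algebra $\mathcal A=\mathcal A_z^+(t_j)$ with $z\in\varphi(\tilde Y)$. By our assumption, $\mathcal A$ contains some $\gamma\ne1$. If this monodromy were Zariski dense, $\mathcal A$ would contain all $H$-conjugates of $\gamma$. These generate $H$, so $\mathcal A=\operatorname{End}(W)$, contrary to Lemma 2.3. By Lemma 2.4, every $v_\sigma$ is therefore exact on every $U_j$.

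Since $\nu h\le n\le\dim D\le h|\Sigma|$, we can choose a set $I=\{\sigma_1,\dots,\sigma_\nu\}$ of $\nu$ distinct elements of $\Sigma$. The class of $v_{\sigma_j}$ lifts to $H^*(Y,U_j;\mathbb R)$. As the $U_j$ cover $Y$, the form
$$v=v_{\sigma_1}\wedge\dots\wedge v_{\sigma_\nu}$$
is exact.

On the other hand $\dim D_I\le n$, so $\varphi_I$ is generically a submersion by Lemma 2.2. Hence $v$ is semipositive and not identically zero. Its integral against a power of a Kähler form is then positive, which is a contradiction. ∎

We now drop the assumption on $n$.

**Proposition 2.6.** *There is a constant $c$ with the following property. There exist a resolution $\pi:T\to S$, a nef $\mathbb Q$-divisor $A\preceq c\,\pi^*\Lambda$ and a point $t\in T$ such that $\epsilon(A,t)\ge n$.*

*Proof.* If $n<\nu h$, resolve the birational linear system given by Theorem 1.4. Its moving part has Seshadri constant at least $1$ at a general point, and we let $A$ be $n$ times this moving part. From now on assume $n\ge\nu h$.

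**Step 1.** Let $L_\sigma$ be the pull-back to $Y$ of the canonical bundle of $D_\sigma$, and put $L=|\Sigma|^{-1}\sum_\sigma L_\sigma$. This is a nef $\mathbb Q$-divisor which descends to $S$.

Let $I\subset\Sigma$ have $\lfloor n/h\rfloor$ elements. By Lemma 2.2, the map $\varphi_I^*\Omega^1_{D_I}\to\Omega^1_Y$ is injective. So Theorem 1.3 gives $\sum_{\sigma\in I}L_\sigma\preceq K_Y$. Averaging over all such $I$, we get
$$nL\preceq2hK_Y.$$
It is therefore enough to find a constant $a>0$ and a smooth point $s\in S$ with $\epsilon(L,s)\ge a$. We may then take $A=(n/a)\pi^*L$.

**Step 2.** By Proposition 2.5, there is a nonempty Euclidean open set of points $y\in Y$ whose period $z$ satisfies $\ell_z(\gamma)\ge\delta/3$ for all $\gamma\ne1$. Choose such a $y$ where $Y\to S$ is étale, and such that the whole fiber of $Y\to\Gamma\backslash D$ containing $y$ is finite. Let $s$ be the image of $y$ in $S$.

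Use the Harish-Chandra realization of $D_\sigma$ with origin $z_\sigma$. Let $\mathcal B_\sigma$ be its Bergman kernel, and put
$$\psi_\sigma(x)=\log\frac{\mathcal B_\sigma(x,x)}{\mathcal B_\sigma(0,0)},\qquad\omega_\sigma=i\partial\bar\partial\psi_\sigma.$$
Up to the isotropy group of the origin, each point lies in a fixed maximal polydisc. There $\psi_\sigma=-p_\sigma\sum_j\log(1-|x_j|^2)$, where $p_\sigma$ is the genus of $D_\sigma$, and the gradient of $\psi_\sigma$ is tangent to the polydisc. It follows that
$$|\partial\psi_\sigma|^2_{\omega_\sigma}=p_\sigma\sum_j|x_j|^2\le\psi_\sigma,\qquad d_\sigma(0,x)\le C'\big(\sqrt{\psi_\sigma}+\psi_\sigma\big)$$
for a constant $C'$.

Let $\psi$ and $\omega$ be the averages of the $\psi_\sigma$ and of the $\omega_\sigma$. Then
$$|\partial\psi|_\omega^2=\frac1{|\Sigma|}\sum_\sigma|\partial\psi_\sigma|^2_{\omega_\sigma}\le\psi,\qquad d(z,\cdot)\le C'\big(\sqrt\psi+\psi\big).$$
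The first inequality says that $\log\psi$ is plurisubharmonic. By the second, there is a constant $a>0$ such that $d(z,\cdot)<\delta/6$ on $\{\psi\le a\}$. The $\Gamma$-translates of this compact set are therefore disjoint.

**Step 3.** On $\{\psi\le a\}$ put
$$u=\log(\psi/a)+1-\psi/a.$$
This function vanishes to first order along $\psi=a$. Extend it $\Gamma$-invariantly, and by zero outside the translates. Then $i\partial\bar\partial u\ge-\omega/a$ on $D$.

The induced function on $Y$ has finitely many poles. At each point of the orbit $Gy$, it is at most $\log|x|^2+O(1)$ in local coordinates. Since $\omega/2\pi$ represents $c_1(L)$, integration over any curve $C\subset Y$ gives
$$L\cdot C\ge a\sum_{y'\in Gy}\operatorname{mult}_{y'}C.$$
Applying this to the preimages of curves through $s$, we get $\epsilon(L,s)\ge a$. ∎

## 3. Extension of pluricanonical forms

We keep the notation of Section 1. Our aim is to extend pluricanonical forms from the fibers of $f$ in bounded degree.

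Fix $m\ge2$ with $P_m(F)>0$. Let $\pi:T\to S$ be a generically finite surjective morphism from a smooth projective variety. Let $Z$ be a resolution of the main component of $X\times_ST$, with projections $p:Z\to X$ and $g:Z\to T$. Put
$$\mathcal E=g_*\big(\omega_Z\otimes p^*\omega_X^{\otimes(m-1)}\big).$$
Over a dense open set $T^\circ$, the map $\pi$ is étale and $\mathcal E$ is a vector bundle whose fiber at $t$ is $H^0(F_{\pi(t)},mK_{F_{\pi(t)}})$.

**Lemma 3.1.** *After shrinking $T^\circ$, the following holds. Let $M$ be a Cartier divisor and $\Xi$ an effective $\mathbb Q$-divisor on $T$ such that $(m-1)\pi^*\Lambda-M-\Xi$ is ample. Then there is a subsheaf $\mathcal F\subset\mathcal E(-M)$, equal to $\mathcal E(-M)\otimes\mathcal J(\Xi)$ on $T^\circ$, such that $H^1(T,\mathcal F)=0$ and $(\operatorname{alb}_T)_*\mathcal F$ satisfies $IT_0$.*

*Proof.* The metric $e^{-\theta}$ on $K_{X'/Y}$ given by Theorem 1.5.a is $G$-invariant, so it descends to $K_X-f^*\Lambda$. Write
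$$(m-1)p^*K_X-g^*M=(m-1)p^*(K_X-f^*\Lambda)+g^*\Xi+g^*(\text{ample}).$$
This gives a singular metric on the left hand side whose curvature dominates the pull-back of a Kähler form on $T$. Let $\mathcal J$ be its multiplier ideal, and put
$$\mathcal F=g_*\big(\omega_Z\otimes p^*\omega_X^{\otimes(m-1)}\otimes\mathcal J\big)(-M).$$
The vanishing statements follow from Theorem 1.5.b, applied to $g$ and to $\operatorname{alb}_T\circ g$, and twisting by flat line bundles.

For $s\in H^0(F,mK_F)$, the definition of $\theta$ gives $|s|^2\le\|s\|^2e^{m\theta}$, where $\|s\|^{2/m}=\int_{F'}|s|^{2/m}$. Also $\theta$ is locally bounded above. So the Hermitian norm $\int_F|s|^2e^{-(m-1)\theta}$ on $\mathcal E$ is locally bounded above and below over a dense open set independent of $M$ and $\Xi$. This gives the description of $\mathcal F$ there. ∎

The next lemma replaces Proposition 2.6 when integrality fails.

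**Lemma 3.2.** *Suppose that some trace of $\rho$ is not an algebraic integer. Then, for a suitable choice of the model $Y$, there are a generically finite surjective morphism $\pi:T\to S$ of degree at most $h!$ and a Cartier divisor $M$ on $T$ such that:*

*a. $T$ is smooth, projective and of maximal Albanese dimension;*

*b. $M\preceq6(h^2+1)\pi^*\Lambda$;*

*c. for all $t\ne t'$ in a dense open subset of $T$ and all $P\in\operatorname{Pic}^0(T)$, some section of $M+P$ vanishes at $t'$ but not at $t$.*

*Proof.* **Step 1.** The entries of $\Gamma$ lie in a finitely generated field. Embed this field in a finite extension $\mathbb K$ of some $\mathbb Q_p$, so that the given trace has absolute value greater than $1$. Then $\Gamma$ is unbounded in $H(\mathbb K)$.

The polynomial $\chi$ which Theorem 1.2 attaches to $Y$ is $G$-invariant, since its pull-back to $X'$ comes from $X$. Let $T_0$ be the normalization of $S$ in the field of definition of its roots $\eta_i$. This is a Galois cover of degree at most $h!$. The $\eta_i$ are holomorphic on any resolution $T$ of $T_0$, because they become holomorphic on a generically finite cover.

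The Stein factorization of $\operatorname{alb}_T$ is Galois equivariant, so it induces rational fibrations of $S$ and of $Y$. Let $V$ be a general fiber of the latter, taken connected and on a smooth model. All the $\eta_i$ vanish on $V$. By Theorem 1.2, $\rho(\pi_1(V))$ is a bounded normal subgroup of $\rho(\pi_1(Y))$.

If this subgroup were nontrivial, it would be Zariski dense. Its $\mathcal O_{\mathbb K}$-span would then be a lattice in $\operatorname{End}(\mathfrak h_{\mathbb K})$ normalized by $\rho(\pi_1(Y))$, and $\Gamma$ would be bounded. So it is trivial, and $V$ is a point by generic largeness. This proves a.

**Step 2.** Let $\beta:Y_1\to Y$ be the normalization of $Y$ in the compositum of $\mathbb C(Y)$ and $\mathbb C(T_0)$, and let $B$ be its reduced branch divisor. Choose $Y$ so that $B$ has simple normal crossings. Then $Y_1$ has quotient singularities, and
$$\beta^*K_Y\le K_{Y_1}\le\beta^*(K_Y+B).$$
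The product of the differences $\eta_i-\eta_j$ over all ordered pairs of distinct roots is a nonzero section of $S^e\Omega^1_Y$, with $e\le h^2$. It vanishes along $B$, because the roots are locally single valued wherever their values are distinct. Theorem 1.3.b gives $B\preceq h^2K_Y$.

The cover $Y_1\to T_0$ is Galois. So $K_{Y_1}$ is the pull-back of $\Lambda_0=K_{T_0}+\Delta_0$, where $(T_0,\Delta_0)$ is klt and the nonzero coefficients of $\Delta_0$ are at least $1/2$. By the above, $\Lambda_0$ is big and $\Lambda_0\preceq(h^2+1)\Lambda$ on $T_0$.

Let $\mu:T\to T_0$ be a log resolution. Let $\Theta$ be the reduced divisor formed by the exceptional divisors and the strict transform of $\Delta_0$. Then $L=K_T+\Theta\ge\mu^*\Lambda_0$ is big, and $Q=K_T+L$ satisfies $\mu_*Q\le2\Lambda_0$.

**Step 3.** We show that $3Q$ has property c, arguing as in [CH2]. Write $a=\operatorname{alb}_T$. By Nadel vanishing for asymptotic multiplier ideals [La, 11.2], the sheaves
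$$\mathcal G_1=a_*\big(\mathcal O(Q)\otimes\mathcal J(\|L\|)\big),\qquad\mathcal G_2=a_*\big(\mathcal O(2Q)\otimes\mathcal J(\|Q+L\|)\big)$$
satisfy $IT_0$. Take $t\ne t'$ in the open set where $a$ is finite and both ideals are trivial.

By Theorem 1.6 and base change, for general $P$ there is a section of $\mathcal G_1\otimes P$ which vanishes at neither point. The product of two such sections is a section of a twist of $\mathcal G_2$. Hence for *every* $P$ there is a section of $\mathcal G_2\otimes P$ not vanishing at $t'$.

It follows that the kernel of the evaluation map $\mathcal G_2\to\mathbb C_{a(t')}$ at $t'$ also satisfies $IT_0$. So for general $P'$, some section of $2Q+P'$ vanishes at $t'$ but not at $t$. Multiplying by a section of $Q+P-P'$ which is nonzero at $t$, we get the required section of $3Q+P$.

Finally, blow up $T$ so that the sum of the base ideals of all the systems $|3Q+P|$ becomes an invertible ideal $\mathcal O(-E)$. Put $M=3Q-E$. Then $M$ is nef and satisfies c. Since $\mu_*M\le6\Lambda_0$, the negativity lemma gives $M\le6\mu^*\Lambda_0$. This proves b. ∎

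**Theorem 3.3.** *There is an integer $m(H)$ with the following property. Let $\rho:\pi_1(X)\to H$ be Zariski dense. After a birational modification of $X$, there is a fiber space $f:X\to S$ with $\dim S>0$ such that $\rho$ is trivial on the general fiber and, for each $m\ge m(H)$, the restriction map*
$$H^0(X,mK_X)\longrightarrow H^0(F_{s_1},mK_{F_{s_1}})\oplus H^0(F_{s_2},mK_{F_{s_2}})$$
*is surjective for all $s_1\ne s_2$ in a dense open subset of $S$.*

*Proof.* We may replace $\rho$ by a Zariski dense representation with smaller kernel. So we may assume that $\rho$ is either strongly integral or has a non-integral trace. Take $f$ as in Section 1. We may also assume that $P_m(F)>0$.

Suppose that $\rho$ is strongly integral. Take $T$, $A$ and $c$ as in Proposition 2.6, and let $m-1>2c$. Since $\Lambda$ is big, we can write
$$(m-1)\pi^*\Lambda-2A\sim_{\mathbb Q}3A_0+E$$
with $A_0$ ample and $E$ effective. The inequality $\epsilon(A+A_0,t)>n$ holds at one point, and hence on a dense open set, by openness of ampleness.

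Let $t_1\ne t_2$ lie in this set and in $T^\circ\setminus\operatorname{Supp}E$. On the blow-up of these two points, the divisor $2(A+A_0)-nE_1-nE_2$ is ample. So there is an effective $\Xi'\sim_{\mathbb Q}2(A+A_0)$ with $\mathcal J(\Xi')=\mathfrak m_{t_1}\mathfrak m_{t_2}$.

Apply Lemma 3.1 with $M=0$ and $\Xi=\Xi'+E$. The fibers of $\mathcal E$ at $t_1$ and $t_2$ are direct summands of $\mathcal E/\mathcal F$, and $H^1(\mathcal F)=0$. Since $H^0(T,\mathcal E)=H^0(X,mK_X)$, the assertion follows.

Suppose now that $\rho$ has a non-integral trace. Take $T$ and $M$ as in Lemma 3.2. Put $r=2\deg\pi\le2\,h!$, and let $m-1>6r(h^2+1)$. Then $(m-1)\pi^*\Lambda-(r-1)M$ is big. By Lemma 3.1 and Theorem 1.6, on a dense open subset of $T$ the fibers of $\mathcal E(-(r-1)M)$ are spanned by sections of its twists by elements $P\in\operatorname{Pic}^0(T)$.

Let $t_1,\dots,t_r$ be the points over $s_1$ and $s_2$. By Lemma 3.2.c, for each $i$ and each $P$ there is a section of $(r-1)M-P$ which vanishes at all of these points except $t_i$. Multiplying sections, we see that $H^0(T,\mathcal E)$ maps onto the direct sum of the fibers of $\mathcal E$ at the $t_i$. Applying the trace map $p_*\omega_Z\to\omega_X$ gives the assertion. ∎

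## 4. Proof of the Main Theorem

Let $m(h)\ge4$ be an integer bounding $m(H)$ for the finitely many groups $H$ of dimension at most $h$.

**Lemma 4.1.**

*a. In Theorem 3.3, suppose that $m\ge m(H)$ and that $|mK_F|$ defines the Iitaka fibration of a very general fiber $F$. Then $|mK_X|$ defines the Iitaka fibration of $X$.*

*b. Let $X_1\to X$ be an étale Galois cover of degree $j$. If $|mK_{X_1}|$ defines the Iitaka fibration, then so does $|jmK_X|$. If $P_m(X_1)\ge2$, then $P_{jm}(X)\ge2$.*

*Proof.* a. By Theorem 3.3, the map $f$ factors through the $m$-canonical map of $X$, and the latter restricts to the $m$-canonical map of $F$. So its very general fibers are Iitaka fibers of $F$. Every pluricanonical map of $X$ contracts these.

b. For $s\in H^0(X_1,mK_{X_1})$, the norm $\prod_gg^*s$ is a $jm$-canonical form on $X$. Its value at a general point $x$, regarded as a polynomial in $s$, is the product of the evaluations at the points over $x$. By unique factorization, the $jm$-canonical image of $x$ determines the $m$-canonical images of these points. Both assertions follow. ∎

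**Lemma 4.2.** *Let $X$ be of general type, with a generically large representation in the upper triangular subgroup of $GL_N(\mathbb C)$. Then $|(2N+4)K_X|$ is birational.*

*Proof.* The image $\Gamma$ is residually finite, and it is solvable of derived length at most $N$. Following Kollár, we first find a finite quotient of $\Gamma$ for which the corresponding cover $X_1$ has $|2K_{X_1}|$ birational.

Write $eK_X\sim A+E$ with $A$ very ample and $E$ effective, and fix $b\gg0$. The subvarieties of $A$-degree at most $b$ form a bounded family. So the monodromy groups of their normalizations fall into finitely many conjugacy classes. Choose a finite quotient of $\Gamma$ in which each of the infinite ones has order greater than $b$.

Every positive dimensional subvariety of $X_1$ through a very general point now has $A$-degree greater than $b$. By [EKL, Theorem 3.1], for $b$ large the Seshadri constant of $A/e$ at a general point of $X_1$ exceeds $2\dim X$. By Nadel vanishing $|2K_{X_1}|$ is birational, and hence so is $|4K_{X_1}|$.

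The cover $X_1\to X$ is a tower of at most $N$ abelian covers. So it suffices to prove the following for one step $Z\to V$ of this tower: if $m\ge4$ is even and $|mK_Z|$ is birational, then $|(m+2)K_V|$ is birational.

The direct image of $\mathcal O_Z$ is a sum of torsion line bundles $\tau$, which form a group. Nadel vanishing gives
$$h^0(2K_V+\tau)=\chi\big(\mathcal O(2K_V+\tau)\otimes\mathcal J(\|K_V\|)\big)=P_2(V)$$
(compare [CH1, Lemma 2.1]). This number is positive by Theorem 1.7.b. Choose $0\ne t_\tau\in H^0(2K_V+\tau)$, and put $u_\tau=t_\tau/t_0\in\mathbb C(Z)$.

Let $k\subset\mathbb C(V)$ be the field generated by the ratios of $(m+2)$-canonical forms. It contains $u_\tau u_{-\tau}$ and $u_\tau u_{\tau'}u_{-\tau-\tau'}$. Hence $\bigoplus_\tau ku_\tau$ is a subfield of $\mathbb C(Z)$. For $s\in H^0(mK_V+\tau)$ we have $(s/t_0^{m/2})u_{-\tau}\in k$, so $s/t_0^{m/2}$ lies in this subfield. These functions generate $\mathbb C(Z)$. Taking Galois invariants, we get $k=\mathbb C(V)$. ∎

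**Lemma 4.3.** *Let $\mathbf G$ be a linear algebraic group with homomorphisms to simple adjoint groups $H_j$ of dimension at most $h$, and let $m\ge m(h)$. Consider the varieties $X$ with a generically large $\rho:\pi_1(X)\to\mathbf G$ such that each induced $\rho_j:\pi_1(X)\to H_j$ is trivial or Zariski dense.*

*If $|mK_X|$ defines the Iitaka fibration whenever all the $\rho_j$ are trivial, then it does so for all these varieties. The same holds if we consider only varieties of general type.*

*Proof.* We use induction on $\dim X$. Suppose that some $\rho_j$ is Zariski dense, and apply Theorem 3.3 to it. Let $F$ be a very general fiber.

The restriction of $\rho$ to $F$ is generically large. The image of $\pi_1(F)$ in $\pi_1(X)$ is normal, so its image in each $H_i$ is trivial or Zariski dense. If $X$ is of general type, so is $F$. We conclude by the inductive hypothesis and Lemma 4.1.a. ∎

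**Theorem 4.4.** *Let $X$ be a smooth projective variety with a generically large representation of any rank. Suppose that the Zariski closure of the image is connected and reductive, with simple factors of dimension at most $h$. Then for every $m\ge m(h)$, the system $|mK_X|$ defines the Iitaka fibration, and $X$ is birational to an abelian variety if and only if $P_m(X)=1$.*

*Proof.* Apply Lemma 4.3 to the simple factors $H_j$ of the adjoint group. If all the $\rho_j$ are trivial, the monodromy is central, and hence abelian. An abelian representation has finite image on the fibers of the Albanese map. So in this case the variety has maximal Albanese dimension, and Theorem 1.7.a applies. This proves the first assertion.

It follows that $P_m(X)=1$ if and only if $\kappa(X)=0$. In that case no $\rho_j$ is Zariski dense, since otherwise Theorem 3.3 would give $P_m(X)\ge2P_m(F)\ge2$. Thus $X$ has maximal Albanese dimension, and it is birational to an abelian variety by Theorem 1.7.a. ∎

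**Theorem 4.5.** *For every $N$ there is an integer $m_N$ with the following properties. Let $X$ be a smooth projective variety of any dimension, and let $\rho:\pi_1(X)\to GL_N(\mathbb C)$ be generically large.*

*a. If $\rho$ is semisimple, then $|m_NK_X|$ defines the Iitaka fibration. Moreover, $X$ is birational to an étale quotient of an abelian variety if and only if $P_{m_N}(X)=1$.*

*b. If $X$ is of general type, then $|mK_X|$ is birational for all $m\ge m_N+2$.*

*Proof.* Let $\mathbf G$ be the Zariski closure of the image, and let $\mathfrak s$ be the quotient of its Lie algebra by the radical. Let $\mathbf G_1\subset\mathbf G$ be the subgroup acting on $\mathfrak s$ by inner automorphisms. Since $\dim\mathfrak s\le N^2$, the index of $\mathbf G_1$ divides an integer $J'$ depending only on $N$. Let $X_1\to X$ be the corresponding Galois cover.

The group $\mathbf G_1$ maps onto the adjoint group $\prod_jH_j$ of $\mathfrak s$, and $\pi_1(X_1)$ has Zariski dense image in each $H_j$. The identity component of the kernel $\mathbf R$ is the radical of $\mathbf G$. Put
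$$m'=4(2N+4)\cdot J(N)!\cdot m(N^2),\qquad m_N=J'm'.$$

Consider any smooth projective $V$ with a generically large representation in $\mathbf R$. By Theorem 1.8, it has an étale Galois cover $V_1$ of degree at most $J(N)$ with triangular monodromy.

In case a, the radical is a torus, so $\mathbf R$ contains no nontrivial unipotent element. The monodromy of $V_1$ is then abelian, and $|4K_{V_1}|$ defines the Iitaka fibration by Theorem 1.7.a. In case b, we need only consider $V$ of general type, and then $|(2N+4)K_{V_1}|$ is birational by Lemma 4.2.

In both cases $|m'K_V|$ defines the Iitaka fibration, by Lemma 4.1.b. By Lemma 4.3 so does $|m'K_{X_1}|$, and by Lemma 4.1.b so does $|m_NK_X|$. Together with Theorem 1.7.b, this proves b and the first assertion of a.

In case a, it follows that $P_{m_N}(X)=1$ if and only if $\kappa(X)=0$. This condition holds for étale quotients of abelian varieties. Conversely, suppose that $\kappa(X)=0$. Then $\kappa(X_1)=0$, so $\mathfrak s=0$ by Theorem 3.3. Hence $X$ has an étale Galois cover $X_2$ of maximal Albanese dimension, and $X_2\to\operatorname{Alb}(X_2)$ is birational and equivariant.

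For a cyclic group, having a fixed point is an equivariant birational invariant of smooth projective varieties [RY, Appendix]. So the Galois group acts freely on $\operatorname{Alb}(X_2)$, and $X$ is birational to the quotient. ∎

**Corollary 4.6.** *Let $X$ be any smooth projective variety. If $P_e(X)=P_{em_N}(X)=1$ for some $e\ge1$, then every representation $\pi_1(X)\to GL_N(\mathbb C)$ has virtually solvable image.*

*Proof.* Otherwise $\mathfrak s\ne0$, in the notation of the preceding proof. Since $P_e(X_1)>0$, Theorem 3.3 gives $P_{em'}(X_1)\ge2$. By Lemma 4.1.b we get $P_{em_N}(X)\ge2$, a contradiction. ∎

*Remark.* Let $p$ be an odd prime, $B$ the Jacobian of the curve $y^2=x^p-1$, and $E$ an elliptic curve. Let $\mu_p$ act on $B$ in the natural way and on $E$ by translations, and put $X=(B\times E)/\mu_p$. Then $K_X$ has order $p$, so $P_m(X)=0$ unless $p$ divides $m$.

The group $\pi_1(X)$ is virtually abelian, so it has a faithful semisimple representation. This representation is generically large, as the universal cover of $X$ is an affine space. Hence the integer in Theorem 4.5.a must depend on $N$.

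Furthermore, $\pi_1(X)=H_1(B,\mathbb Z)\rtimes\mathbb Z^2$, where $H_1(B,\mathbb Z)$ is isomorphic to an ideal of $\mathbb Z[\mu_p]\subset\mathbb C$ and $\mathbb Z^2$ acts through a character $\chi$. If $\eta$ is a faithful character of $\mathbb Z^2$, then
$$(v,\lambda)\longmapsto\eta(\lambda)\begin{pmatrix}\chi(\lambda)&v\\0&1\end{pmatrix}$$
is a faithful representation of rank two. So semisimplicity cannot be omitted from Theorem 4.5.a. We do not know whether the bound in Theorem 4.5.b can be made independent of $N$.
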